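\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\argmax}{arg\,max}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hX}{\hat X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Rank and optimal value of the semidefinite relaxation\\ of the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Goemans--Williamson semidefinite program with an $n\times n$ Gaussian cost matrix. Its solution is the ground state of the Sherrington--Kirkpatrick spin glass when the number of spin components is unrestricted. We prove that, with high probability, the solution has rank of order $n^{2/5}$ and the optimal value falls short of $2n$ by a term of order $n^{3/5}$. The exponent $2/5$ was predicted by Hastings in 2000, while the best rigorous upper bound known to us was the deterministic bound $\sqrt{2n}$. As an application, we determine the width at which the Burer--Monteiro factorization becomes exact, and the order of the energy correction at every width. The proof adds a vanishing Ridge penalty to the program and studies the Jacobian of the resulting solution map. Gaussian integration by parts bounds the trace of this Jacobian from above, and an explicit variation shows that the trace contains a term proportional to the squared rank.
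\end{abstract}

\noindent\textbf{Keywords:} semidefinite programming, vector spin glass, Burer--Monteiro factorization, Ridge smoothing, Stein's formula.

\section{Introduction}\label{sec:intro}

Semidefinite programming has been a standard way to relax hard combinatorial problems since the work of Goemans and Williamson on Max-Cut \cite{GW}. The same program is used for synchronization and community detection \cite{MS,JMRT}, and in statistical physics it describes vector spin glasses with many components \cite{Has,AM}. The rank of its solution matters in all these settings. It is the number of spin components that the ground state uses, and the smallest width at which a low-rank solver \cite{BM} can reach the optimum.

This paper studies the program
\begin{equation}\label{eq:sdp}
F(W)=\max_{X\in\cE}\ip{W}{X},\qquad
\cE=\{X\in\R^{n\times n}: X\succeq0,\ X_{11}=\dots=X_{nn}=1\},
\end{equation}
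where $W$ is drawn from the Gaussian orthogonal ensemble (GOE), scaled so that its spectrum fills $[-2,2]$. The maximizer $\hX$ is almost surely unique, and we ask for the size of
\[
r:=\rank\hX .
\]
A dimension count gives $r(r+1)/2\le n$ \cite{Bar,Pat}. Hastings \cite{Has} predicted that the Gaussian problem stays far below this bound, with $r$ of order $n^{2/5}$.

\subsection{Results at a glance}

Our main result confirms the prediction. With high probability,
\begin{equation}\label{eq:glance}
r\asymp n^{2/5},\qquad 2n-F(W)\asymp n^{3/5},\qquad \|\hX\|_F^2\asymp n^{8/5},
\end{equation}
with absolute constants and no logarithmic factors. The formal statement is Theorem~\ref{th:main}.

A first application concerns $\mathbb Z_2$ synchronization, where a rank-one signal is added to $W$. There \eqref{eq:glance} holds for all signal strengths up to and including the critical one (Corollary~\ref{cor:sync}).

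A second application concerns the value $F_m(W)$ obtained by restricting \eqref{eq:sdp} to matrices of rank at most $m$. We show that
\[
2n-F_m(W)\asymp \frac{n}{\min(m,n^{2/5})}\qquad\text{simultaneously for all }m\ge1,
\]
and that the restriction becomes exact at a width of order $n^{2/5}$ (Corollary~\ref{cor:width}).

\subsection{Related work}

The exponent $2/5$ was derived heuristically in \cite{Has}. Aspelmeier and Moore \cite{AM} interpreted it as a generalized Bose--Einstein condensation into $n^{2/5}$ states, and numerical studies include \cite{AM,LDY}. These arguments are not rigorous.

Montanari and Sen \cite{MS} proved that $F(W)/n\to2$. Their lower bound normalizes the projection onto the top eigenvectors of $W$, and Lemma~\ref{lm:lower} is a quantitative form of that construction. Mei et al.\ \cite{MMMO} showed that every local maximum at width $m$ is within $O(n/m)$ of $F(W)$. Neither result bounds $r$ from above, because a matrix of large rank can be very close to one of small rank.

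For generic costs, the factorized problem has no spurious second-order critical points once $m(m+1)/2>n$ \cite{BVB}, and this order of width cannot be lowered for general costs \cite{WW}. When the constraints are Gaussian as well as the cost, the law of the rank is given by conic integral geometry \cite{AB}. That approach needs rotationally invariant constraints, which \eqref{eq:sdp} does not have. Recent work on other random semidefinite programs, such as ellipsoid fitting \cite{KS}, locates feasibility thresholds. To our knowledge, no bound $r=o(\sqrt n)$ had been proved for \eqref{eq:sdp}, and the order of $2n-F(W)$ had not been established.

\subsection{Precise analysis of a perturbed program}

The main difficulty is the upper bound on $r$, since the rank is a discontinuous function of $\hX$. Bellec and Koriyama \cite{BK} met a similar obstacle in robust regression. They needed to control the trace of a Jacobian, which for the Huber loss is a count of inliers minus the dimension. Their remedy was to add a vanishing Ridge penalty, and to integrate by parts in the noise so that the trace is replaced by an inner product involving no derivatives. We take this idea from their paper. It builds on Stein's formula \cite{Stein,BZ}, and the link between such traces and dimensions of faces is due to Meyer and Woodroofe \cite{MW}.

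For $\mu=1/n$, define the smoothed solution map
\begin{equation}\label{eq:ridge}
\hX_\mu(A)=\argmax_{X\in\cE}\ \ip{A}{X}-\frac\mu2\|X\|_F^2 .
\end{equation}
It is Lipschitz, and $\hX_\mu(W+\mu\hX)=\hX$. We work at the shifted point $W+\mu\hX$, where smoothing leaves the solution, and hence its rank, unchanged. Let $\cJ$ be the Jacobian of $\hX_\mu$ at that point. The bound on $r$ follows from two steps:
\begin{enumerate}
\item[(I)] Integration by parts, in an exponential form, gives $\frac2n\tr\cJ\le 2n+Cn^{3/5}$.
\item[(II)] An explicit variation of $\hX$ gives $\frac2n\tr\cJ\ge 2n+c\,r^2-Cn^{4/5}$.
\end{enumerate}
The leading terms cancel, leaving $r^2\le Cn^{4/5}$. In (II), rotating the range of $\hX$ already accounts for $2n-Cn^{4/5}$. The term $c\,r^2$ comes from the $r(r+1)/2$ directions in which $\hX$ can move inside its own range. These directions are available however small the nonzero eigenvalues of $\hX$ are, which is why the argument detects the exact rank.

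\subsection{Organization}

Section~\ref{sec:main} states the main theorem, and Section~\ref{sec:width} applies it to low-rank factorizations. Section~\ref{sec:outline} states the intermediate results and deduces the theorem from them. The remaining proofs are in the supplement.

\subsection{Notation}

We write $\ip AB=\tr(A^\top B)$, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_{op}$ for the Euclidean, Frobenius and operator norms. The $i$-th row of a matrix $M$ is $M_i$. For $u\in\R^n$, $\|u\|_{(m)}^2$ is the sum of the $m$ largest values of $u_i^2$. The letters $c,C$ denote positive absolute constants that may change between occurrences, and $n$ is always large. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $A>0$, its probability is at least $1-n^{-A}$ for all $n\ge n_0(A)$.

\section{Rank and value of the relaxation}\label{sec:main}

\begin{assumption}\label{as:goe}
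$W$ is symmetric, with independent entries $W_{ij}\sim N(0,1/n)$ for $i<j$ and $W_{ii}\sim N(0,2/n)$.
\end{assumption}

Equivalently, $W$ is a centered Gaussian vector with covariance $(2/n)\,\mathrm{Id}$ in the Euclidean space of symmetric matrices. The convex function $F$ is differentiable almost everywhere, so $\hX$ is almost surely unique.

Both \eqref{eq:sdp} and its dual are strictly feasible. Hence there are multipliers $\nu\in\R^n$ satisfying the KKT conditions
\begin{equation}\label{eq:kkt}
S:=\diag(\nu)-W\succeq0,\qquad S\hX=0,\qquad \sum_i\nu_i=F(W).
\end{equation}
Write $\hX=VV^\top$, where $V\in\R^{n\times r}$ has unit rows $v_i$. Then
\begin{equation}\label{eq:kkt2}
SV=0,\qquad \nu_i=(W\hX)_{ii},\qquad \ip WX=F(W)-\ip SX\quad\text{for all }X\in\cE.
\end{equation}

\begin{theorem}\label{th:main}
Let Assumption~\ref{as:goe} hold. There are absolute constants $0<c<C$ such that, w.o.p.,
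\begin{gather*}
c\,n^{2/5}\le\rank\hX\le C\,n^{2/5},\\
c\,n^{3/5}\le 2n-F(W)\le C\,n^{3/5},\qquad
c\,n^{8/5}\le\|\hX\|_F^2\le C\,n^{8/5}.
\end{gather*}
\end{theorem}

The proof is in Section~\ref{sec:outline}. The last bound says that the root mean square overlap $\ip{v_i}{v_j}$ between two spins has order $n^{-1/5}$.

\begin{remark}
The diagonal of $W$ does not affect $\hX$ and shifts $F(W)$ by $\tr W\sim N(0,2)$. The theorem therefore also holds for the model with zero diagonal. We do not prove that $r/n^{2/5}$ converges, and we do not treat non-Gaussian costs.
\end{remark}

\begin{corollary}\label{cor:sync}
Let $\theta\in[0,1]$ and $\sigma\in\{-1,1\}^n$. Theorem~\ref{th:main} remains true, with the same constants, when the cost matrix is $W+(\theta/n)\sigma\sigma^\top$.
\end{corollary}

See Appendix~\ref{app:cor} for the proof.

\section{Width of low-rank factorizations}\label{sec:width}

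For an integer $m\ge1$, let
\[
F_m(W)=\max\Bigl\{\sum_{i,j}W_{ij}\ip{x_i}{x_j}:\ x_1,\dots,x_n\in\R^m,\ \|x_i\|=1\Bigr\}.
\]
This is the Burer--Monteiro problem of width $m$. Up to sign and scale, it is also the ground state energy of the $m$-component Sherrington--Kirkpatrick model.

\begin{corollary}\label{cor:width}
Let Assumption~\ref{as:goe} hold. W.o.p., for all $m\ge1$,
\[
\frac{c\,n}{\min(m,n^{2/5})}\le 2n-F_m(W)\le\frac{C\,n}{\min(m,n^{2/5})}.
\]
Moreover, $F_m(W)=F(W)$ for $m\ge Cn^{2/5}$, and $F_m(W)<F(W)$ for $m<cn^{2/5}$.
\end{corollary}

See Appendix~\ref{app:cor} for the proof. The corollary concerns global maxima, and makes no claim about the absence of spurious local maxima at width $Cn^{2/5}$.

\section{Outline of the proof}\label{sec:outline}

From now on Assumption~\ref{as:goe} is in force. Set
\[
\eta=n^{-2/5},\qquad z=2+\eta,\qquad G=(zI-W)^{-1},\qquad d_i=\nu_i-z,\qquad D=\diag(d),
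\]
so that $S=G^{-1}+D$. Let $P$ be the orthogonal projection onto the range of $\hX$.

\subsection{Estimates that involve no derivatives}

The first two lemmas show that using only $k$ directions costs an energy of order $n/k$.

\begin{lemma}\label{lm:upper}
W.o.p., every $X\in\cE$ satisfies $\ip WX\le 2n-\|X\|_F^2/(12n)+n^{11/20}$.
\end{lemma}

\begin{lemma}\label{lm:lower}
W.o.p., $F_k(W)\ge2n-Cn/k$ for all $1\le k\le\lceil n^{2/5}\rceil$.
\end{lemma}

Spreading over $k$ eigenvectors of $W$ costs an energy of order $n(k/n)^{2/3}$. The two costs balance at $k=n^{2/5}$, which leads to the following estimates.

\begin{proposition}\label{prop:first}
W.o.p.,
\[
c\,n^{3/5}\le2n-F(W)\le Cn^{3/5},\qquad \|\hX\|_F^2\le Cn^{8/5},\qquad
\sum_i d_i\le0,\qquad \|d\|^2\le Cn^{3/5}.
\]
\end{proposition}

We also need the range of $\hX$ to be spread evenly over most coordinates.

\begin{lemma}\label{lm:deloc}
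W.o.p., there is a set $K\subset\{1,\dots,n\}$ with $|K|\le2n^{4/5}$ such that
\[
\max_{i\notin K}|d_i|\le1,\qquad \sum_{i\notin K}P_{ii}^2\le C\,\frac{r^2}{n}.
\]
\end{lemma}

These results are proved in Appendices~\ref{app:first} and~\ref{app:deloc}.

\subsection{The Jacobian of the smoothed program}

Step (I) is a general fact about linear optimization with a Gaussian cost. It is an exponential version of Stein's formula, obtained from the change of variables for nonlinear shifts of a Gaussian measure (cf.\ \cite{Ram}).

\begin{proposition}\label{prop:stein}
Let $\mathcal K\subset\R^N$ be nonempty, compact and convex. Let $g\sim N(0,vI_N)$ and $\mu>0$. Write $x=\argmax_{u\in\mathcal K}\ip gu$ and $x_\mu(y)=\argmax_{u\in\mathcal K}\ip yu-\mu\|u\|^2/2$. Almost surely, $x_\mu(g+\mu x)=x$ and $x_\mu$ is differentiable at $g+\mu x$. Its Jacobian $\cJ$ at that point satisfies, for all $a>0$,
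\[
\PP\Bigl(v\tr\cJ>\ip gx+\frac\mu2\|x\|^2+\frac{va}{\mu}\Bigr)\le e^{-a}.
\]
\end{proposition}

Step (II) is specific to \eqref{eq:sdp}.

\begin{proposition}\label{prop:trace}
Let $\mu=1/n$, and let $\cJ$ be the Jacobian of the map \eqref{eq:ridge} at $W+\mu\hX$. W.o.p.,
\[
\frac1n\tr\cJ\ge n+c\,r^2-Cn^{4/5}.
\]
\end{proposition}

Both propositions are proved in Appendix~\ref{app:jac}.

\subsection{Back to the original program}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Proposition~\ref{prop:stein} with $\mathcal K=\cE$, $v=2/n$, $\mu=1/n$ and $a=n^{3/5}$. W.o.p.,
\begin{align*}
2n+2c\,r^2-2Cn^{4/5}&\le\tfrac2n\tr\cJ&&\text{by Proposition~\ref{prop:trace}}\\
&\le F(W)+\|\hX\|_F^2/(2n)+2n^{3/5}&&\text{by Proposition~\ref{prop:stein}}\\
&\le2n+Cn^{3/5}&&\text{by Proposition~\ref{prop:first}}.
\end{align*}
Hence $r\le Cn^{2/5}$. The Cauchy--Schwarz inequality gives $n^2=(\tr\hX)^2\le r\|\hX\|_F^2$. Thus the upper bound on $\|\hX\|_F^2$ yields $r\ge cn^{2/5}$, and the upper bound on $r$ yields $\|\hX\|_F^2\ge cn^{8/5}$. The remaining bounds are in Proposition~\ref{prop:first}.
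\end{proof}

\appendix
\section*{SUPPLEMENT}

\section{Standard tools and resolvent bounds}\label{app:tools}

We use the following known results.

\begin{enumerate}
\item[(T1)] \emph{Concentration} \cite{LT,Mec}. Let $\xi$ be a GOE matrix, a uniform unit vector in $\R^n$, or a Haar element of $SO(n)$. If $f$ is $L$-Lipschitz for the Euclidean (Frobenius) norm, then $\PP(|f(\xi)-\E f(\xi)|>t)\le2e^{-cnt^2/L^2}$.

\item[(T2)] \emph{Sudakov--Fernique inequality with drift} \cite{Vit}. Let $(Y_t)$ and $(Z_t)$ be continuous centered Gaussian processes on a compact set, with $\E(Y_s-Y_t)^2\le\E(Z_s-Z_t)^2$ for all $s,t$. Then $\E\max_t(Y_t+h_t)\le\E\max_t(Z_t+h_t)$ for every continuous deterministic $h$.

\item[(T3)] \emph{Rigidity} \cite{EYY}, in a weak form. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $W$, let $\rho_{sc}$ be the semicircle density, and define $\gamma_j$ by $\int_{\gamma_j}^2\rho_{sc}=j/n$. W.o.p., $\max_j|\lambda_j-\gamma_j|\le n^{-1/2}$. Recall that $2-\gamma_j\asymp(j/n)^{2/3}$.

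\item[(T4)] \emph{Hanson--Wright inequality}. If $w$ has independent $N(0,1/n)$ entries and $A$ is a fixed symmetric matrix, then $\PP(|w^\top Aw-\tr A/n|>t\|A\|_F/n)\le2e^{-ct}$ for $t\ge1$.
\end{enumerate}

The eigenvector matrix $O$ of $W$ can be taken Haar distributed on $SO(n)$ and independent of the eigenvalues.

\begin{lemma}\label{lm:res}
W.o.p., $\|W\|_{op}\le2+n^{-1/2}$, $G\succ0$, and
\[
\tr G\ge n-Cn^{4/5},\qquad \max_i(G^2)_{ii}\le Cn^{1/5},\qquad
\sum_i\Bigl((G^2)_{ii}-\frac{\tr G^2}{n}\Bigr)^2\le Cn .
\]
\end{lemma}

\begin{proof}
Condition on eigenvalues satisfying (T3). The first two claims are immediate. Moreover $z-\lambda_j\ge c(\eta+(j/n)^{2/3})$, and comparing sums with integrals gives
\[
\|G\|_{op}\le Cn^{2/5},\qquad \tr G^2\le Cn\eta^{-1/2}=Cn^{6/5},\qquad \tr G^4\le Cn\eta^{-5/2}=Cn^2 .
\]
With $z'=2+2\eta$ we have $z-\lambda_j\le z'-\gamma_j$, so
\[
\tr G\ge n\int_{-2}^{\gamma_1}\frac{\rho_{sc}(x)}{z'-x}\,dx
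\ge n\,\frac{z'-\sqrt{z'^2-4}}{2}-\frac1{2\eta}\ge n-Cn^{4/5}.
\]

The quantity $(G^2)_{ii}^{1/2}$ is a $\|G\|_{op}$-Lipschitz function of the $i$-th row of $O$, with mean at most $(\tr G^2/n)^{1/2}\le Cn^{1/10}$. By (T1), it exceeds its mean by $n^{1/10}$ with probability at most $2\exp(-cn^{2/5})$.

Finally, $(G^2)_{ii}$ has mean $\tr G^2/n$ and variance at most $2\tr G^4/n^2\le C$. The square root of the last sum in the lemma therefore has mean at most $C\sqrt n$. It is a $2\|G\|_{op}^2$-Lipschitz function of $O$, so it exceeds its mean by $\sqrt n$ with probability at most $2\exp(-cn^{2/5})$.
\end{proof}

\section{Proofs of the estimates on the value}\label{app:first}

\subsection{Proof of Lemma~\ref{lm:upper}}

The argument is a Gaussian comparison of the kind used for replica-symmetric bounds. Every $X\in\cE$ can be written as $UU^\top$, where $U\in\R^{n\times n}$ has unit rows and $L=U^\top U=\diag(\ell_1,\dots,\ell_n)$. Let $\Gamma\in\R^{n\times n}$ have independent $N(0,1)$ entries, and set
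\[
Y_U=\ip W{UU^\top},\qquad Z_U=\frac2{\sqrt n}\ip\Gamma{UL^{1/2}} .
\]
For two such matrices $U,U'$, with $R=U^\top U'$,
\begin{align*}
\frac n2\bigl[\E(Z_U-Z_{U'})^2-\E(Y_U-Y_{U'})^2\bigr]
&=\|L\|_F^2+\|L'\|_F^2+2\|R\|_F^2-4\sum_a\sqrt{\ell_a\ell'_a}\,R_{aa}\\
&\ge2\sum_a\bigl(R_{aa}-\sqrt{\ell_a\ell'_a}\bigr)^2\ge0 .
\end{align*}
The vector $p=\ell/n$ lies in the probability simplex, and $\|X\|_F^2/n=n\|p\|^2$. Put $y_i(p)=\sum_ap_a\Gamma_{ia}^2$. Since the rows of $U$ are unit vectors, $Z_U\le2\sum_i\sqrt{y_i(p)}$.

Let $\varphi(y)=\sqrt y$ for $y\ge1/4$ and $\varphi(y)=y+1/4$ for $0\le y\le1/4$. Then $\varphi$ is $1$-Lipschitz and
\[
\sqrt y\le\varphi(y)\le\frac{1+y}2-\frac{(y-1)^2}{8(1+y)} .
\]
For $y=y_i(p)$ we have $\E y=1$, $\E(y-1)^2=2\|p\|^2$, and
\[
\E[(y-1)^2(1+y)]=4\|p\|^2+8\sum_ap_a^3\le12\|p\|^2 .
\]
By the Cauchy--Schwarz inequality, $\E[(y-1)^2/(1+y)]\ge\|p\|^2/3$. Hence $\E\varphi(y)\le1-\|p\|^2/24$.

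Let $\varepsilon_i$ be independent random signs. Then
\begin{align*}
&\E\max_{X\in\cE}\Bigl[\ip WX+\frac{\|X\|_F^2}{12n}\Bigr]\\
&\quad\le\E\max_p\Bigl[2\sum_i\varphi(y_i(p))+\frac{n\|p\|^2}{12}\Bigr]&&\text{by (T2)}\\
&\quad\le2n+2\,\E\max_p\sum_i\bigl[\varphi(y_i(p))-\E\varphi(y_i(p))\bigr]&&\text{by the bound on }\E\varphi(y)\\
&\quad\le2n+4\,\E\max_a\sum_i\varepsilon_i\Gamma_{ia}^2&&\text{by symmetrization and contraction \cite{LT}}\\
&\quad\le2n+C\sqrt{n\log n}&&\text{by Bernstein's inequality}.
\end{align*}
Since $\|X\|_F\le n$ on $\cE$, the maximum on the left is an $n$-Lipschitz function of $W$. Applying (T1) with $t=n^{11/20}/2$ completes the proof. \qed

\subsection{Proof of Lemma~\ref{lm:lower}}

Let $\tilde U$ be $\sqrt{n/k}$ times the $n\times k$ matrix of top eigenvectors of $W$. Let $\rho_i$ be its row norms, and let $U$ be obtained by normalizing its rows. The variable $k\rho_i^2/n$ has the Beta$(k/2,(n-k)/2)$ law and is independent of the eigenvalues. Thus
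\[
\E(1-\rho_i)^2\le\E(1-\rho_i^2)^2\le2/k .
\]
Let $T=\lambda_1I-W\succeq0$. On the event in (T3) we have $\|T\|_{op}\le5$, and
\begin{align*}
F_k(W)&\ge n\lambda_1-\|T^{1/2}U\|_F^2\\
&\ge n\lambda_1-2\|T^{1/2}\tilde U\|_F^2-10\|U-\tilde U\|_F^2\\
&\ge2n-C\sqrt n-Cn(k/n)^{2/3}-10\sum_i(1-\rho_i)^2 .
\end{align*}
Off that event we use $F_k(W)\ge-n\|W\|_{op}$, which contributes $o(1)$ to the expectation.

For $k\le\lceil n^{2/5}\rceil$, both $\sqrt n$ and $n(k/n)^{2/3}$ are at most $Cn/k$. Hence $\E F_k(W)\ge2n-Cn/k$. Finally, $F_k$ is $n$-Lipschitz and $n/k\ge n^{3/5}/2$, so (T1) and a union bound over $k$ give the claim. \qed

\subsection{Proof of Proposition~\ref{prop:first}}

Lemma~\ref{lm:lower} with $k=\lceil n^{2/5}\rceil$ gives $F(W)\ge2n-Cn^{3/5}$. Lemma~\ref{lm:upper} with $X=\hX$ then gives $\|\hX\|_F^2\le Cn^{8/5}$.

Now take $k=\lfloor c_1n^{2/5}\rfloor$, with $c_1$ so small that $\sqrt k\,\|\hX\|_F\le n/2$. In an eigenbasis of $W$, the diagonal entries of $\hX$ are nonnegative and sum to $n$, and the first $k$ of them sum to at most $n/2$. By (T3),
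\[
F(W)\le\tfrac n2(\lambda_1+\lambda_{k+1})\le2n-cn^{3/5}.
\]
In particular $\sum_id_i=F(W)-nz\le0$.

Finally, $SV=0$ reads $DV=-(zI-W)V$. As $V$ has unit rows and $0\preceq zI-W\preceq5I$,
\[
\|d\|^2=\|(zI-W)V\|_F^2\le5\ip{zI-W}{\hX}=5(nz-F(W))\le Cn^{3/5}. \qquad\qed
\]

\section{Delocalization of the range}\label{app:deloc}

A localized vector in the kernel of $S$ would require some multipliers $\nu_i$ to be close to $1$ or smaller. We first exclude this by a cavity argument. A gap of this kind in the local fields of vector spin glasses is familiar in the physics literature \cite{BrM}.

\begin{lemma}\label{lm:field}
W.o.p., $\min_i\nu_i\ge11/10$.
\end{lemma}

\begin{proof}
By symmetry and a union bound, it suffices to treat $i=n$. Let $W'$ be the leading $(n-1)\times(n-1)$ block of $W$, and let $w=(W_{jn})_{j<n}$, which is independent of $W'$. Primes denote the objects of Section~\ref{sec:main} for the cost $W'$. Deleting the last row and column of $\hX$ and using \eqref{eq:kkt2} gives
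\begin{equation}\label{eq:cav}
F(W)\le F(W')+2\nu_n-W_{nn}.
\end{equation}

Up to the factor $\sqrt{(n-1)/n}$, $W'$ is a GOE matrix. So w.o.p.\ $\|W'\|_{op}\le2+o(1)$ and $\|\hX'\|_F\le Cn^{4/5}$. Put $\beta_j=\nu'_j+\|W'\|_{op}$. Then $0\preceq S'\preceq\diag(\beta)$ and $\sum_j\beta_j\le(4+o(1))n$. Also $\|\beta\|\le C\sqrt n$, because $\|\nu'\|=\|W'V'\|_F$. By (T4) with $t=n^{1/10}$ and Gaussian tail bounds, w.o.p.,
\begin{gather*}
\|w\|^2=1+o(1),\qquad w^\top\hX'w=1+o(1),\qquad \sum_j\beta_jw_j^2\le4+o(1),\\
\max\bigl(|W_{nn}|,\max_j|w_j|\bigr)\le n^{-9/20}.
\end{gather*}
Here and below, $o(1)$ denotes a deterministic bound that tends to zero.

Let $e=V'^\top w/\|V'^\top w\|$ and $\alpha_j=\ip{v'_j}e$. Then $\sum_jw_j\alpha_j=(w^\top\hX'w)^{1/2}=1+o(1)$, and
\[
\sum_jw_j^2\alpha_j^2\le n^{-9/10}\|\hX'\|_{op}=o(1).
\]
Consider the unit vectors
\[
x_n=e,\qquad x_j=\frac{v'_j+w_je/4}{\|v'_j+w_je/4\|}\quad(j<n).
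\]
Uniformly in $j<n$, a Taylor expansion gives
\[
\|x_j-v'_j\|\le(1+o(1))\frac{|w_j|}4,\qquad
\ip{x_j}e=\alpha_j+\frac{w_j}4(1-\alpha_j^2)+O(w_j^2).
\]
Let $M$ have rows $x_j-v'_j$ for $j<n$. By \eqref{eq:kkt2} for $W'$,
\[
\sum_{j,k<n}W_{jk}\ip{x_j}{x_k}=F(W')-\ip M{S'M}\ge F(W')-\sum_j\beta_j\|M_j\|^2\ge F(W')-\frac14-o(1).
\]
The last row and column contribute
\[
W_{nn}+2\sum_{j<n}w_j\ip{x_j}e=2+\frac12+o(1).
\]
Hence $F(W)\ge F(W')+9/4-o(1)$, and \eqref{eq:cav} yields $\nu_n\ge9/8-o(1)$.
\end{proof}

\begin{lemma}\label{lm:sparse}
W.o.p., for all $1\le m\le n$ and all unit vectors $u$,
\[
u^\top Wu+\frac{19}{20}\|u\|_{(m)}^2\le2+C\,\frac mn\log\frac{en}m+n^{-2/5}.
\]
\end{lemma}

\begin{proof}
Let $g\sim N(0,I_n)$ and $\rho=\|g\|/\sqrt n$. For unit vectors $u,u'$,
\[
\E(u^\top Wu-u'^\top Wu')^2=\tfrac4n(1-\ip u{u'}^2)\le\tfrac4n\|u-u'\|^2 .
\]
So (T2) lets us replace $u^\top Wu$ by $2\ip gu/\sqrt n$ in the expected maximum. With $s=\|u\|_{(m)}$,
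\begin{align*}
\frac{2\ip gu}{\sqrt n}+\frac{19}{20}s^2
&\le2\rho\sqrt{1-s^2}+\frac{2s\|g\|_{(m)}}{\sqrt n}+\frac{19}{20}s^2\\
&\le2\rho+|\rho-1|-\frac{s^2}{20}+\frac{2s\|g\|_{(m)}}{\sqrt n}&&\text{by }2\sqrt{1-s^2}\le2-s^2\\
&\le2\rho+|\rho-1|+\frac{20\|g\|_{(m)}^2}n .
\end{align*}
We have $\E\rho\le1$ and $\E|\rho-1|\le\sqrt{2/n}$. By Jensen's inequality,
\[
\exp\Bigl(\frac{\E\|g\|_{(m)}^2}{4m}\Bigr)\le\frac1m\sum_i\E e^{g_i^2/4}=\frac{\sqrt2\,n}m .
\]
The maximum over $u$ in the lemma is a $1$-Lipschitz function of $W$. We conclude by (T1) with $t=n^{-2/5}/2$ and a union bound over $m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:deloc}]
Since $\|d\|^2\le Cn^{3/5}$, at most $m_0=\lceil Cn^{13/15}\rceil$ indices satisfy $\nu_i<2-n^{-2/15}$. Let $u$ be a unit vector in the range of $\hX$. Then $Su=0$, and Lemma~\ref{lm:field} gives, for $m\ge m_0$,
\[
u^\top Wu=\sum_i\nu_iu_i^2\ge2-n^{-2/15}-\frac9{10}\|u\|_{(m)}^2 .
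\]
Combining this with Lemma~\ref{lm:sparse} bounds $\|u\|_{(m)}^2/20$ for $m\ge m_0$. For $m<m_0$ we use $\|u\|_{(m)}\le\|u\|_{(m_0)}$. Altogether, for every $m$,
\[
\|u\|_{(m)}^2\le C\,\frac mn\log\frac{en}m+Cn^{-2/15}\log n=:\omega(m).
\]
Summing over an orthonormal basis of the range shows that any $m$ diagonal entries of $P$ add up to at most $r\,\omega(m)$. Hence the $m$-th largest one, $P_{(m)}$, is at most $r\,\omega(m)/m$, and
\[
\sum_{m>n^{4/5}}P_{(m)}^2\le Cr^2\Bigl(\frac1{n^2}\sum_{m=1}^n\log^2\frac{en}m+n^{-16/15}\log^2n\Bigr)\le C\,\frac{r^2}n .
\]
Let $K$ consist of the indices of the $\lfloor n^{4/5}\rfloor$ largest $P_{ii}$, together with the at most $Cn^{3/5}$ indices for which $|d_i|>1$.
\end{proof}

\section{Bounds on the trace of the Jacobian}\label{app:jac}

\subsection{Proof of Proposition~\ref{prop:stein}}

The point $x_\mu(y)$ is the Euclidean projection of $y/\mu$ onto $\mathcal K$. So $x_\mu$ is $(1/\mu)$-Lipschitz, and it is the gradient of the convex function
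\[
f_\mu(y)=\max_{u\in\mathcal K}\ip yu-\mu\|u\|^2/2 .
\]
Wherever its Jacobian $\cJ(y)$ exists, it is symmetric with eigenvalues in $[0,1/\mu]$.

Let $\Psi(y)=y-\mu x_\mu(y)$. By the optimality conditions, $\Psi(y)=g$ if and only if $y=g+\mu u$ for some maximizer $u$ of $\ip g\cdot$ over $\mathcal K$, and in that case $x_\mu(y)=u$. For almost every $g$ this maximizer is unique, so that $\Psi^{-1}(g)=\{g+\mu x\}$.

Let $\mathcal A$ be the set of $y$ at which $\cJ(y)$ exists and $\det(I-\mu\cJ(y))>0$. Since $\Psi$ is Lipschitz, Rademacher's theorem and the area formula \cite[Chapter 3]{EG} show that $\Psi(\mathcal A^c)$ is Lebesgue null. Thus $g+\mu x\in\mathcal A$ almost surely.

Let $\phi$ be the density of $N(0,vI_N)$. Then
\begin{align*}
1\ge\int_{\mathcal A}\phi(y)\,dy
&=\int\frac{\phi(g+\mu x)}{\det(I-\mu\cJ)}\,dg&&\text{by the area formula}\\
&\ge\E\exp\Bigl(\mu\tr\cJ-\frac{\mu\ip gx}v-\frac{\mu^2\|x\|^2}{2v}\Bigr)&&\text{by }(1-t)^{-1}\ge e^t .
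\end{align*}
Markov's inequality gives the result. \qed

\subsection{Proof of Proposition~\ref{prop:trace}}

Fix $W$ such that $\cJ$ exists and the conclusions of Proposition~\ref{prop:first} and Lemmas~\ref{lm:deloc} and~\ref{lm:res} hold. Let $H$ be an independent GOE matrix, and let $\E_H$ denote expectation over $H$. For fixed symmetric $A$ and fixed vectors $x,y$,
\begin{equation}\label{eq:moments}
\E_H\ip H{\cJ H}=\frac2n\tr\cJ,\qquad
\E_H[HAH]=\frac{(\tr A)I+A}n,\qquad
\E_H(x^\top Hy)^2\le\frac{2\|x\|^2\|y\|^2}n .
\end{equation}

\paragraph{Step 1: a variational lower bound.}
Let $M\in\R^{n\times r}$ satisfy $\ip{M_i}{v_i}=0$ for all $i$, and put $\dot X=MV^\top+VM^\top$. Normalizing the rows of $V+sM$ gives a matrix $V(s)=V+sM+O(s^2)$. Then $X(s)=V(s)V(s)^\top$ belongs to $\cE$, and $X(s)=\hX+s\dot X+O(s^2)$. By \eqref{eq:kkt2},
\[
\ip W{X(s)}=F(W)-s^2\ip M{SM}+O(s^3).
\]
Write $A_0=W+\mu\hX$, so that $f_\mu(A_0)=F(W)+\mu\|\hX\|_F^2/2$. Using $X(s)$ as a feasible point,
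\begin{align*}
f_\mu(A_0+sH)&\ge\ip{W+sH}{X(s)}-\frac\mu2\|X(s)-\hX\|_F^2+\frac\mu2\|\hX\|_F^2\\
&=f_\mu(A_0)+s\ip H\hX+s^2\Bigl(2\ip{HV}M-\ip M{SM}-\frac\mu2\|\dot X\|_F^2\Bigr)+O(s^3).
\end{align*}
The left-hand side equals $f_\mu(A_0)+s\ip H\hX+s^2\ip H{\cJ H}/2+o(s^2)$. Letting $s\to0$,
\begin{equation}\label{eq:var}
\frac12\ip H{\cJ H}\ge2\ip{HV}M-\ip M{SM}-\frac1{2n}\|\dot X\|_F^2 .
\end{equation}
This holds for each $H$ and each admissible $M$, so $M$ may depend on $H$.

\paragraph{Step 2: the choice of $M$.}
Let $\mathcal L$ be the space of symmetric matrices $Y$ with $Y=PYP$ and $Y_{ii}=0$ for all $i\in K$. Its dimension $\ell$ satisfies
\begin{equation}\label{eq:dim}
r^2/2-2n^{4/5}\le\ell\le r^2 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\mathcal L$, let $\hX^+$ be the pseudo-inverse of $\hX$, and let $\tau\in(0,1)$ be a constant chosen below. Define
\begin{gather*}
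N=GHV,\qquad Y=\tau n\,\Pi H,\qquad \tilde N=\tfrac12Y\hX^+V,\\
a_i=(GH\hX)_{ii},\qquad b_i=\tfrac12Y_{ii},\qquad q_i=a_i+b_i,\qquad Q=\diag(q),
\end{gather*}
and take
\[
M=N+\tilde N-QV .
\]
We have $NV^\top=GH\hX$ and $\tilde NV^\top=Y/2$. Therefore $\ip{M_i}{v_i}=a_i+b_i-q_i=0$, and $M$ is admissible.

Next, $S\tilde N=0$ because $SP=0$, and $SN=HV+DN$ because $S=G^{-1}+D$. Expanding, the two terms $2\ip{HV}{QV}$ cancel, and we obtain the identity
\[
2\ip{HV}M-\ip M{SM}=\ip{HV}N-\ip N{DN}+\ip HY+2\sum_id_ia_iq_i-\ip{QV}{SQV}.
\]
Since $S\preceq\diag(|d_i|+5)$, the last inner product is at most $\sum_i(|d_i|+5)q_i^2$. Since $(\hX^2)_{ii}\le n$, we also have
\[
\|\dot X\|_F\le2\|GH\hX\|_F+\|Y\|_F+2\|Q\hX\|_F,\qquad \|Q\hX\|_F^2\le n\|q\|^2 .
\]
Finally, $b_i=0$ whenever $|d_i|>1$. Thus \eqref{eq:var} gives
\begin{equation}\label{eq:master}
\begin{aligned}
\frac12\ip H{\cJ H}\ge{}&\Bigl[\ip{HV}N-\ip N{DN}-C\sum_i(1+|d_i|)a_i^2-\frac Cn\|GH\hX\|_F^2\Bigr]\\
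&+\Bigl[\ip HY-C\|b\|^2-\frac Cn\|Y\|_F^2\Bigr],
\end{aligned}
\end{equation}
where $C$ does not depend on $\tau$.

\paragraph{Step 3: the first bracket.}
We use \eqref{eq:moments} and $\tr\hX=n$. The main term satisfies
\[
\E_H\ip{HV}N=\tr G+\tfrac1n\tr(G\hX)\ge n-Cn^{4/5}.
\]
Next, $\E_H\ip N{DN}=\sum_id_i(G^2)_{ii}+\frac1n\sum_id_i(G\hX G)_{ii}$. Because $\sum_id_i\le0$,
\[
\sum_id_i(G^2)_{ii}\le\sum_id_i\Bigl((G^2)_{ii}-\frac{\tr G^2}n\Bigr)\le C\sqrt n\,\|d\|\le Cn^{4/5}.
\]
Using $\|\hX\|_{op}\le Cn^{4/5}$ and $\sum_i|d_i|\le\sqrt n\,\|d\|\le Cn^{4/5}$,
\[
\frac1n\sum_id_i(G\hX G)_{ii}\le\frac1n\|\hX\|_{op}\max_i(G^2)_{ii}\sum_i|d_i|\le Cn^{4/5}.
\]
For the third term, $\E_Ha_i^2\le\frac2n(G^2)_{ii}(\hX^2)_{ii}\le Cn^{-4/5}(\hX^2)_{ii}$. With $1+|d_i|\le2+d_i^2$ and $(\hX^2)_{ii}\le n$, this gives
\[
\sum_i(1+|d_i|)\E_Ha_i^2\le Cn^{-4/5}\bigl(2\|\hX\|_F^2+n\|d\|^2\bigr)\le Cn^{4/5}.
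\]
For the fourth term, $\tr G^2\le Cn^{6/5}$ gives
\[
\frac1n\E_H\|GH\hX\|_F^2\le\frac2{n^2}\tr G^2\,\|\hX\|_F^2\le Cn^{4/5}.
\]
So the first bracket in \eqref{eq:master} has expectation at least $n-Cn^{4/5}$.

\paragraph{Step 4: the second bracket.}
As $H$ has covariance $(2/n)\,\mathrm{Id}$,
\[
\E_H\ip HY=2\tau\ell,\qquad \frac1n\E_H\|Y\|_F^2=2\tau^2\ell .
\]
Let $e_i$ be the $i$-th standard basis vector. Then $\|\Pi(e_ie_i^\top)\|_F\le\|Pe_ie_i^\top P\|_F=P_{ii}$, and $Y_{ii}=0$ for $i\in K$. By Lemma~\ref{lm:deloc},
\[
\E_H\|b\|^2=\frac{\tau^2n}2\sum_{i\notin K}\|\Pi(e_ie_i^\top)\|_F^2\le\frac{\tau^2n}2\sum_{i\notin K}P_{ii}^2\le C\tau^2r^2 .
\]
By \eqref{eq:dim}, the second bracket has expectation at least $\tau r^2-4n^{4/5}-C\tau^2r^2$. Choose the absolute constant $\tau$ so that $C\tau\le1/2$. Taking $\E_H$ in \eqref{eq:master} yields
\[
\frac1n\tr\cJ\ge n+\frac\tau2r^2-Cn^{4/5}. \qquad\qed
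\]

\section{Proofs of the corollaries}\label{app:cor}

\subsection{Proof of Corollary~\ref{cor:sync}}

We use the second moment method for spiked matrices (cf.\ \cite{PWBM}). The conclusion of Theorem~\ref{th:main} is invariant under conjugating the cost by a diagonal sign matrix, so we may take $\sigma$ uniform on $\{-1,1\}^n$. Let $\Lambda$ be the likelihood ratio of the spiked law with respect to the GOE. With $\sigma'$ an independent copy of $\sigma$,
\[
\E\Lambda^2=\E\exp\Bigl(\frac{\theta^2\ip\sigma{\sigma'}^2}{2n}\Bigr)\le n+1 .
\]
Indeed, $\ip\sigma{\sigma'}$ takes $n+1$ values, and each value $k$ has probability at most $e^{-k^2/(2n)}$ by Hoeffding's inequality. By the Cauchy--Schwarz inequality, an event of GOE probability $\delta$ has spiked probability at most $\sqrt{(n+1)\delta}$. Hence events that hold w.o.p.\ under the GOE also hold w.o.p.\ under the spiked law. \qed

\subsection{Proof of Corollary~\ref{cor:width}}

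The upper bound on $2n-F_m(W)$ is Lemma~\ref{lm:lower} with $k=\min(m,\lceil n^{2/5}\rceil)$.

For the lower bound, suppose first that $m\le n^{2/5}$. Every $X\in\cE$ of rank at most $m$ has $\|X\|_F^2\ge n^2/m$, so Lemma~\ref{lm:upper} gives
\[
2n-F_m(W)\ge\frac n{12m}-n^{11/20}\ge\frac n{13m}.
\]
If $m>n^{2/5}$, we use $F_m(W)\le F(W)\le2n-cn^{3/5}$.

Finally, since $\hX$ is unique, $F_m(W)=F(W)$ if and only if $m\ge r$. The last assertion thus follows from Theorem~\ref{th:main}. \qed

\end{document}
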